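\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\renewcommand{\phi}{\varphi}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Definition}{Definition}[section]

\begin{document}

\title[the orbit problem in the plane]{On decidability of the orbit problem for planar polynomial maps}
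\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Our aim is to settle the Orbit Problem for polynomial maps in two variables. We give an algorithm that takes a polynomial self-map $f$ of the affine plane and two points $P$ and $Q$, all defined over the algebraic numbers, and decides whether $f^n(P)=Q$ for some $n\geq 0$. Nothing is assumed about $f$. The proof rests on the intersection theory of divisors at infinity. We show that, unless $f$ preserves a fibration, the heights along its integral orbits obey a maximum principle outside a computable curve. We then study the iterated preimages of the curves on which heights can collapse, and control the visits of an orbit to these curves by Runge's method.
\end{abstract}

\maketitle

\section{Introduction}
We solve a reachability problem for nonlinear recurrences by methods of birational geometry of surfaces. The question comes from program verification, but the arguments are addressed to readers who know algebraic surfaces and heights. Algebraic numbers are given exactly, and we use freely the standard algorithms for factoring polynomials, computing images and normalizing curves.

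{\bf Problem.} (Orbit Problem) Given a polynomial map $f:\A^d\to \A^d$ and points $P,Q\in\A^d$, all defined over $\Qb$, decide whether $f^n(P)=Q$ for some $n\geq 0$.

For linear maps this was solved by Kannan and Lipton \cite{KL}. For polynomial maps it is posed, under the name of point-to-point reachability, by M\"ullner, Moosbrugger and Kov\'acs \cite{MMK}. They show that, with $d$ unrestricted, it is at least as hard as the Skolem Problem for linear recurrences. A solution of the latter was recently announced \cite{Skolem}, while the Orbit Problem is still listed as open in \cite{Moosbrugger}, where the version with an inequality as the target is proved undecidable. One can decide whether $P$ is periodic \cite{Whang}, and $p$-adic certificates settle some individual orbits \cite{Terskii}. The case $d=1$ is easy. For $d=2$, canonical heights give an answer for special classes, such as the maps that extend to endomorphisms of $\PP^2$ \cite{CS} and the H\'enon maps \cite{Silverman}. We know of no earlier algorithm for arbitrary maps of the plane.

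\begin{Theorem} The Orbit Problem is decidable in dimension two.
\end{Theorem}

The obvious plan is to iterate $f$ until the height of $f^n(P)$ is too large for the orbit to come back to $Q$. The first difficulty is that there is no known way to tell what is too large: the height may rise for a long time and then fall. The second is that it may fall in a single step. For instance, if $f=(AB,AC)$, then any orbit that meets the curve $A=0$ goes to the origin. So one has to decide whether an orbit ever lands on certain curves. With respect to $f$, an irreducible curve $\Gamma$ is of one of four kinds.

kind 1) Some iterate of $f$ contracts $\Gamma$ to a point.

kind 2) Some iterate maps $\Gamma$ onto a periodic curve whose return map is birational.

kind 3) The restrictions of the iterates of $f$ to $\Gamma$ have unbounded degrees.

kind 4) None of the above.

The maps that preserve a polynomial fibration reduce to dimension one. For all other dominant maps we prove three things. There are no curves of kind 4. Outside finitely many curves, the height along an integral orbit has no large interior maximum. Finally, an integral orbit can make a late entry into a given curve of kind 1 or 2 only at finitely many computable points, unless that curve is governed by an invariant pencil. Curves of kind 3 cause no trouble. Together these facts bound the time at which $Q$ can be reached.

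Our framework is the theory of valuations and divisors at infinity of Favre and Jonsson \cite{FJ} and of Boucksom, Favre and Jonsson \cite{BFJ}. The closest earlier work is Xie's proof of the dynamical Mordell--Lang conjecture for the plane \cite{Xie}, see also \cite{XieVal}. From it we take the idea of following a backward chain of curves with few places at infinity, and of separating the case where the invariant class is carried by finitely many valuations. Xie's proof uses Siegel's theorem and gives no algorithm. We use Runge's theorem instead, so we must allow curves of any genus and places of large degree. Other height inequalities for plane maps can be found in \cite{JW} and \cite{MW}. Passing from points of large height to a limiting family of valuations is in the spirit of \cite{GVF}.

Section 2 sets up the language and states the results that we quote from dynamics. In Section 3 we find conditions that force an invariant fibration. Section 4 deals with backward chains of curves. In Section 5 we convert the geometry into verifiable statements about heights, and Section 6 assembles the algorithm. Section 7 comments on what remains open.

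\section{Basic Notions and First Observations}

In Sections 2--4, $k$ is a subfield of $\C$, $R=k[x,y]$, and $f$ is a dominant polynomial self-map of $\A^2$ defined over $k$. We denote by $e$ its topological degree and put $\lambda=\lim (\deg f^n)^{1/n}$. One always has $e\leq\lambda^2$.

A {\bf model} is a surface $X$ obtained from $\PP^2_k$ by blowing up finitely many closed points outside $\A^2$. The components of its boundary $X\setminus\A^2$ form a basis of $\Pic X$, and over $\C$ they form a tree of smooth rational curves (see, e.g., \cite[Proposition 2.1]{Borisov}). Let $\cC=\cC_k$ be the space of real divisors supported on the boundary of some model, where each divisor is identified with its pullbacks to higher models. Let $H\in\cC$ be the line at infinity of $\PP^2$.

By the Hodge Index Theorem, the intersection form is negative definite on $H^\perp$. Completing $H^\perp$, we get a Hilbert space $\cH=\cH_k$ in which $\cC$ is dense. Note that $\cC_k\subset\cC_\C$ and $\cH_k\subset\cH_\C$. We view the elements of $\cH$ as linear functionals on $\cC$. For $Z\in\cH$, let $Z_X$ be its orthogonal projection to the boundary divisors of $X$. For $Z\in\cC$ this is the push-forward. The divisors $Z_X$ converge to $Z$ as $X$ grows. Put
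$$\cP=\{Z\in\cH:\ Z^2\geq 0,\ Z\cdot H\geq 0\}.$$

\begin{Lemma}
1) If $Z,Z'\in\cP$ are nonzero, then $Z\cdot Z'\geq0$, and equality forces them to be proportional.

2) The set $\{Z\in\cP: Z\cdot H=1\}$ is bounded. On it, pointwise convergence on $\cC$ is weak convergence.

3) A linear functional on $\cC$ that is nonnegative on all integral $D$ with $D^2>0$ and $D\cdot H>0$ belongs to $\cP$.
\end{Lemma}

{\bf Proof.} For $u\in H^\perp$, the class $aH+u$ lies in $\cP$ exactly when $\|u\|\leq a$. Now use the Cauchy--Schwarz inequality and the Riesz representation theorem. $\square$

By a {\bf valuation} we mean a map $w:R\to\R\cup\{\infty\}$ that vanishes on $k^*$ and satisfies $w(0)=\infty$, $w(gg')=w(g)+w(g')$ and $w(g+g')\geq\min(w(g),w(g'))$. It is {\bf finite} if $w(g)<\infty$ for all $g\neq0$. Put $|w|=\max(0,-w(x),-w(y))$, so that $w(g)\geq-|w|\deg g$. We say that $w$ is {\bf at infinity} if $|w|>0$.

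For an effective divisor $N$ on a model, $w(N)\geq0$ is the value of $w$ on a local equation of $N$ at the center of $w$. This makes $w$ a linear functional on $\cC$, with $w(H)=|w|$. It is zero if $w$ is not at infinity. If $D\in\cC$ is generated by sections $g_1,\dots,g_m\in R$, then $w(D)=-\min w(g_i)$. Such $D$ span $\cC$, so the functional depends continuously on $w$, for the topology of pointwise convergence. Conversely, a valuation at infinity is determined by its functional: if, say, $w(x)<0$, evaluate it on the polar divisors of $x^mg$ for large $m$.

\begin{Lemma} Let $w_1,\dots,w_r$ be pairwise non-proportional valuations at infinity. Then there is an effective $D\in\cC$ with $w_1(D)>0$ and $w_i(D)=0$ for $i>1$. In particular, the $w_i$ are linearly independent functionals.
\end{Lemma}

{\bf Proof.} For each $i>1$ choose an integral $D_i\in\cC$ with $w_1(D_i)>0>w_i(D_i)$. After blowing up enough nodes of the boundary, any two integral divisors become comparable near each point. So maxima and minima of integral divisors exist in $\cC$, and valuations commute with them. Take $D=\max(0,\min(H,D_2,\dots,D_r))$. $\square$

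For every model $X$, the map $f$ lifts to a morphism from some model $X'$ to $X$. This defines $f^*:\cC\to\cC$, which preserves effective divisors and nef divisors and multiplies the intersection form by $e$. It extends to $\cH$. Its adjoint $f_*$ satisfies $f_*f^*=e$. For a valuation $w$ put $(f_*w)(g)=w(g\circ f)$. Then $(f_*w)(D)=w(f^*D)$, so the two uses of $f_*$ agree.

The next notion records what the product formula says about an integral point of very large height.

\begin{Definition} A {\bf profile} over $k$ is a functional $Z=w_1+\dots+w_r$ on $\cC_k$, where the $w_i$ are finite valuations such that
$$w_1(g)+\dots+w_r(g)\leq0\quad\text{for all nonzero } g\in R.$$
\end{Definition}

The inequality survives if we delete the $w_i$ that are not at infinity, because they are nonnegative on $R$.

\begin{Lemma} Every profile $Z=\sum w_i$ belongs to $\cP$. If $N$ is an effective divisor on a model $X$, and $g\in R$ is an equation of $N\cap\A^2$, then
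$$Z_X\cdot N=\sum w_i(N)-\sum w_i(g).$$
In particular, $Z_X\cdot N\geq\sum w_i(N)$ and $Z_X\cdot N\geq-\sum w_i(g)$.
\end{Lemma}

{\bf Proof.} The divisor $D=N-{\rm div}(g)$ lies in $\cC$, and $Z(D)=\sum w_i(N)-\sum w_i(g)\geq0$. By Riemann--Roch, every integral $D$ with $D^2>0$ and $D\cdot H>0$ has a positive multiple of this form. Apply Lemma 2.1. $\square$

\begin{Lemma} Let $w_{1,n},\dots,w_{r,n}$ be sequences of valuations with bounded $|w_{i,n}|$. Suppose that for each $g\neq0$ we have $\sum_i w_{i,n}(g)\leq0$ for all large $n$. Then the limit of $\sum_iw_{i,n}$ along any non-principal ultrafilter is a profile.
\end{Lemma}

{\bf Proof.} Each sequence $w_{i,n}(g)$ is bounded below. Hence each is eventually bounded above, and the limits are finite valuations. $\square$

Let $\Gamma\subset\A^2_k$ be an irreducible curve. Put $Z_\Gamma=\sum\deg(p)\ord_p$, where $p$ runs over the places of $\Gamma$ at infinity. Then $Z_\Gamma(D)=\Gamma\cdot D$, and $\sum\deg(p)\ord_p(g)\leq0$ if $g$ does not vanish on $\Gamma$. Over $\C$, the valuations $\ord_p$ are called the {\bf branches} of $\Gamma$.

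We write $f(\Gamma)$ for the closure of the image of $\Gamma$. If it is a curve and $\delta$ is the degree of $\Gamma\to f(\Gamma)$, then $f_*Z_\Gamma=\delta Z_{f(\Gamma)}$. By the fundamental inequality of valuation theory, the degrees of the components of $f^{-1}(f(\Gamma))$ over $f(\Gamma)$, counted with multiplicities, add up to at most $e$. In particular, $\delta\leq e$.

\begin{Definition} Put $\deg_n\Gamma=Z_\Gamma(f^{n*}H)$. The curve $\Gamma$ is {\bf slow} if the sequence $\deg_n\Gamma$ is bounded.
\end{Definition}

We need two theorems from complex dynamics.

\begin{Theorem} {\rm(\cite[Theorem C]{FJ})} Suppose $e=\lambda^2$. Then either $f$ is conjugate by a polynomial automorphism of $\C^2$ to a map $(p(x),q(x,y))$, or $\deg f^n=O(\lambda^n)$ and $f$ extends to an endomorphism of a projective compactification of $\C^2$ with at most quotient singularities.
\end{Theorem}

\begin{Theorem} {\rm(\cite[Theorem 3.5]{BFJ}; \cite[Theorems 2.4 and 3.1, and their proofs]{FJ})} Suppose $e<\lambda^2$. There are a class $\theta\in\cP$ with $\theta\cdot H=1$ and $\theta^2=0$, a finite valuation $\nu$ over $\C$ with $|\nu|=1$ and $f_*\nu=\lambda\nu$, and a constant $\kappa>0$, such that
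$$\lambda^{-n}f^{n*}D\longrightarrow\kappa\,\nu(D)\,\theta\quad\text{in norm, for every } D\in\cC_\C.$$
If $\nu$ is not divisorial, then its center on some model is a point at which $f$ is regular and has a superattracting fixed point.
\end{Theorem}

Here ``divisorial'' means proportional to the order along a boundary component of a model, and ``superattracting'' means that the differential is nilpotent. Taking $D=H$, we see that $\theta\in\cH_k$ and $\deg f^n=O(\lambda^n)$. Also $\lambda>1$, $f^*\theta=\lambda\theta$, and therefore $f_*\theta=(e/\lambda)\theta$.

\section{Conditions That Force a Fibration}

\begin{Definition} The map $f$ is {\bf fibered} if $t\circ f=\gamma(t)$ for some nonconstant $t\in\C[x,y]$ and some polynomial $\gamma$ in one variable.
\end{Definition}

If $f$ is defined over $\Qb$, then by the Nullstellensatz $t$ and $\gamma$ can be chosen over $\Qb$. We first dispose of the case $e=\lambda^2$.

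\begin{Lemma} Suppose $e=\lambda^2$ and $f$ is not fibered. Then there are no slow curves, and $Z\cdot f^{n*}H\to\infty$ for every nonzero $Z\in\cP$.
\end{Lemma}

{\bf Proof.} We work over $\C$. The second alternative of Theorem 2.1 holds; let $V$ be the compactification. If $\lambda=1$, then $1$ and the coordinates of all the iterates span a finite-dimensional $f^*$-invariant space. An eigenvector modulo constants gives $t\circ f=at+b$, which is excluded. So $\lambda>1$.

Every ample class on $V$ is represented by a divisor $A$ supported outside $\A^2$, which we regard as an element of $\cC$. For large $C$, the divisor $CH-A$ is effective and lies in $\cP$. Hence $f^{n*}A\cdot A=O(\lambda^n)$. So $f^*/\lambda$ is an isometry of $N^1(V)$ that preserves the nef cone and has bounded positive powers. The closure of these powers is a compact group, and the orbit of $A$ under it is a compact set of ample classes. Thus $f^{n*}A-c\lambda^nA$ is nef for some $c>0$ and all $n$. Both for nonzero $Z\in\cP$ and for $Z=Z_\Gamma$ we get
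$$C\,Z(f^{n*}H)\geq Z(f^{n*}A)\geq c\lambda^nZ(A),\qquad Z(A)>0.\quad\square$$

In the next three lemmas, $e<\lambda^2$.

\begin{Lemma} For every model $X$, the divisor $\theta_X$ is effective and nef. If $\Gamma$ is slow, then $\inf_X\theta_X\cdot\Gamma=0$.
\end{Lemma}

{\bf Proof.} The class $\theta$ is a limit of effective nef divisors, and push-forward preserves both properties. Since $\theta_Y$ is nef and pushes forward to $H$ on $\PP^2$, the negativity lemma gives $\theta_Y\leq H$ for every model $Y$. If $f^{n*}H$ is a divisor on $X$, then
$$\lambda^n\theta_X=\lim_Y\,(f^{n*}\theta_Y)_X\leq f^{n*}H.$$
Hence $\theta_X\cdot\Gamma\leq\lambda^{-n}\deg_n\Gamma$. $\square$

\begin{Lemma} If $\theta\in\cC$, then $f$ is fibered.
\end{Lemma}

{\bf Proof.} We work over $\C$, on a model $X$ with $\theta=\theta_X$. As $\theta$ is effective and nef with $\theta^2=0$, it is orthogonal to all its components. The divisors supported on these components and orthogonal to them form a rational subspace. By Lemma 2.1 this subspace is a line. So $\theta$ is proportional to a primitive effective integral divisor $F$. From $f^*F=\lambda F$ we see that $\lambda$ is an integer.

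Choose $n$ such that $\lambda^n$ is at least the largest coefficient of $F$. Let $\phi:X'\to X$ be a morphism lifting $f^n$, where $X'$ dominates $X$. Let $F'$ be the total transform of $F$ on $X'$. Then $\phi^*F=\lambda^nF'$ and $\phi^*F_{\rm red}\geq F'$.

The bundle $\cO(F)$ has degree zero on each component of $F_{\rm red}$, which is a union of trees of rational curves. So it is trivial on $F_{\rm red}$. Pulling back, $\cO(\lambda^nF')$ is trivial on the scheme $F'$. In the same way, $\cO(F')$ is trivial on $F'_{\rm red}$. If $I$ is the nilradical of $\cO_{F'}$, the kernel of $\Pic F'\to\Pic F'_{\rm red}$ is $H^1(1+I)\cong H^1(I)$. This is a complex vector space, so it has no torsion. Therefore $\cO(F')$ is trivial on $F'$. Since $H^1(X',\cO)=0$, we get $h^0(X',\cO(F'))\geq2$.

Thus some nonconstant polynomial $t$ has poles bounded by $F$. The poles of $t\circ f$ are bounded by $\lambda F$. A nef divisor of square zero is not big, so $t$ and $t\circ f$ are algebraically dependent. The polynomials algebraic over $\C(t)$ form a ring $\C[t_0]$, see \cite{AP}. The polynomial $t_0\circ f$ is algebraic over $\C(t\circ f)$, so it lies in $\C[t_0]$. $\square$

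\begin{Lemma} Suppose $\theta$ is a profile over $k$, and one of the following holds:

a) there are infinitely many slow curves over $k$;

b) $e=\lambda$.

\noindent Then $f$ is fibered.
\end{Lemma}

{\bf Proof.} Write $\theta=w_1+\dots+w_r$, with pairwise non-proportional valuations at infinity. We will show that the residue field of each $w_i$ on $k(x,y)$ is transcendental over $k$. By Zariski's theorem, $w_i$ is then divisorial. The functional $\ord_E$ is represented by the boundary divisor dual to $E$. So $\theta\in\cC$, and Lemma 3.3 applies. By symmetry it suffices to treat $w_1$.

a) Let $g$ be an equation of a slow curve. Lemmas 2.3 and 3.2 give $\sum w_i(g)=0$. By Abhyankar's inequality, the value group of each $w_i$ has rational rank at most two. So the vectors $(w_i(g))_i$ of infinitely many slow curves are linearly dependent over $\Q$. This gives products $a,b$ of equations of slow curves such that $a/b$ is nonconstant and $w_i(a)=w_i(b)$ for all $i$.

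Suppose the residue of $a/b$ at $w_1$ is algebraic, with minimal polynomial $p$ of degree $m$. The nonzero polynomial $c=b^mp(a/b)$ satisfies $w_i(c)\geq mw_i(b)$ for all $i$, with strict inequality for $i=1$. Then $\sum w_i(c)>0$, which contradicts the definition of a profile.

b) Here $f_*\theta=\theta$. By Lemma 2.2, $f_*$ permutes the $w_i$. For the claim about residue fields we may replace $f$ by an iterate, so assume $f_*w_i=w_i$ for all $i$.

We claim that $w_1$ is the only valuation $u$ with $f_*u=w_1$. Any other such $u$ is at infinity and is not proportional to any $w_i$. So Lemma 2.2 gives an effective divisor $D$ on a model $X_0$ with $u(D)>0$ and $\theta\cdot D=0$.

For each boundary component $E$ of $X_0$ with $f_*\ord_E$ at infinity, this valuation is divisorial. Let $X$ be any model on which all these valuations appear. Let $\phi:X'\to X$ be a morphism lifting $f$, where $X'$ dominates $X_0$. Put $N=\phi_*D$. The divisor $\phi^*N-D$ has nonnegative coefficients along the curves not contracted by $\phi$. A curve that $\phi$ contracts to a boundary point is exceptional over $X_0$, by the choice of $X$. So it is orthogonal to $\phi^*N-D$. The negativity lemma, applied to the birational part of the Stein factorization of $\phi$, shows that $\phi^*N\geq D$ near the preimage of the boundary of $X$. This preimage contains the center of $u$. By Lemma 2.3,
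$$f^*\theta_X\cdot D=\theta_X\cdot N\geq w_1(N)=u(\phi^*N)\geq u(D)>0.$$
As $X$ grows, the left side tends to $\lambda\theta\cdot D=0$. This proves the claim.

So the restriction of $w_1$ to the subfield $f^*k(x,y)$ has a unique extension to $k(x,y)$. In residue characteristic zero there is no defect, so $e$ is the product of the ramification index and the residue degree. The ramification index is $1$, because $f_*w_1=w_1$. Hence $f^*$ induces a $k$-endomorphism of the residue field of $w_1$ of degree $e>1$. But every $k$-endomorphism of an algebraic extension of $k$ is surjective. $\square$

\begin{Theorem} (Unbounded Orbit Theorem)

Suppose $f$ is not fibered. Let $(Z_j)_{j\in\Z}$ be profiles over $k$ with $f_*Z_j=Z_{j+1}$ and $Z_0\neq0$. Then the numbers $Z_j\cdot H$ are unbounded.
\end{Theorem}

{\bf Proof.} Suppose they are bounded. We have $Z_{j+n}\cdot H=Z_j\cdot f^{n*}H$, so $e<\lambda^2$ by Lemma 3.1. Dividing by $\lambda^n$ and passing to the limit, we get $Z_j\cdot\theta=0$. So $Z_j=c_j\theta$, where $c_0>0$ and $c_{j+1}=(e/\lambda)c_j$. Boundedness in both directions gives $e=\lambda$. As $\theta=Z_0/c_0$ is a profile, this contradicts Lemma 3.4. $\square$

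\begin{Corollary} Suppose $f$ is not fibered and $\Gamma$ is a slow curve over $\C$. Then some $f^j(\Gamma)$ is a point, or is a periodic curve with birational return map.
\end{Corollary}

{\bf Proof.} The return map of a slow periodic curve has degree one. So if the statement fails, the $f^n(\Gamma)$ are pairwise distinct curves. A nonzero polynomial vanishes on finitely many of them. Fix a non-principal ultrafilter. By Lemma 2.4, the limits $Z_j=\lim_n f_*^{n+j}Z_\Gamma$ are profiles. They satisfy $f_*Z_j=Z_{j+1}$ and $1\leq Z_j\cdot H\leq\sup_n\deg_n\Gamma$, contrary to Theorem 3.1. $\square$

\section{Backward Chains of Curves}

In this section the map $f$ is defined over a number field $K\subset\C$.

\begin{Theorem} (Chain Theorem)

Suppose $f$ is not fibered. Let $\Gamma_0,\Gamma_1,\dots$ be pairwise distinct geometrically irreducible curves over $K$, with $f(\Gamma_{\ell+1})=\Gamma_\ell$. Suppose that $\Gamma_0$ is slow, and that the number of places of $K(\Gamma_\ell)$ at infinity is bounded. Then there are a nonconstant $t\in\Qb(x,y)$, a rational function $\gamma$ over $\Qb$ and an integer $m\geq1$ such that $t\circ f^m=\gamma(t)$ and $t$ is constant on $\Gamma_0$.
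\end{Theorem}

The constant may be $\infty$. The conclusion cannot be replaced by a contradiction. For $f=(x(x-y),2y(x-y))$, the lines $y=2^{-\ell}x$ form such a chain, and $t=y/x$.

{\bf Proof.} All the $\Gamma_\ell$ are slow. By Lemma 3.1, $e<\lambda^2$. Let $d_\ell=\deg\Gamma_\ell$, let $\delta_\ell$ be the degree of $\Gamma_\ell\to\Gamma_{\ell-1}$, and put $\Delta_\ell=\delta_1\cdots\delta_\ell$. We regard $Z_\ell=Z_{\Gamma_\ell}/d_\ell$ as a functional on $\cC_\C$.

\medskip
{\bf Step 1.} {\it The functionals $Z_\ell$ converge pointwise to $\nu$.}

Every $D\in\cC$ lies between $-CH$ and $CH$ for some $C$, so $Z_\ell(D)$ is bounded. An effective divisor contains only finitely many of the $\Gamma_\ell$. By Riemann--Roch and Lemma 2.1, the set $\Lambda$ of cluster points of $(Z_\ell)$ is a weakly compact subset of $\{Z\in\cP:Z\cdot H=1\}$. By Lemma 2.4, the restriction of any $Z\in\Lambda$ to $\cC_K$ is a profile over $K$.

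If $Z\cdot\theta=0$ for some $Z\in\Lambda$, then $Z=\theta$. So $\theta$ is a profile over $K$, which contradicts Lemma 3.4(a). Hence $Z\cdot\theta\geq c$ on $\Lambda$, for some $c>0$.

Now $f^n_*Z_{\ell+n}$ is a positive multiple of $Z_\ell$. So for each $Z\in\Lambda$ and each $n$ there is $Z'\in\Lambda$ with
$$Z(D)=\frac{Z'\cdot f^{n*}D}{Z'\cdot f^{n*}H}\quad\text{for all } D\in\cC_\C.$$
By Theorem 2.2, the right side tends to $\nu(D)$ as $n\to\infty$, uniformly in $Z'\in\Lambda$. So $Z=\nu$.

\medskip
{\bf Step 2.} {\it Over $\C$, each $\Gamma_\ell$ has at most two branches.}

We have $\delta_\ell d_{\ell-1}/d_\ell=Z_\ell(f^*H)\to\lambda$. Hence $\Delta_\ell/d_\ell=(\lambda+o(1))^\ell$. Since $\Delta_\ell\leq e^\ell$ and $e<\lambda^2$,
$$\frac{d_\ell^2}{\Delta_\ell}=\frac{\Delta_\ell}{(\Delta_\ell/d_\ell)^2}\longrightarrow0.$$
Let $\chi_\ell$ be the topological Euler characteristic of the normalization of the affine curve $\Gamma_\ell$. The genus bound for plane curves gives $-\chi_\ell\leq d_\ell^2$. The Riemann--Hurwitz formula gives $-\chi_\ell\geq-\chi_i\Delta_\ell/\Delta_i$ for $i\leq\ell$. Letting $\ell\to\infty$, we get $\chi_i\geq0$ for all $i$. This proves the assertion.

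Every branch of $\Gamma_{\ell-1}$ is the image of a branch of $\Gamma_\ell$. So the number of branches is eventually constant, and from then on the branches correspond bijectively and are totally ramified. Thus for large $\ell$ they form one or two sequences $(w_\ell)$ with
$$f_*w_\ell=\delta_\ell w_{\ell-1}.$$
Call $|w_\ell|/d_\ell$ the {\bf weight} of $w_\ell$. The weights of the branches of $\Gamma_\ell$ add up to $1$.

By a neighborhood of $\nu$ we will mean the set of valuations $w$ at infinity for which $w/|w|$ lies in a given neighborhood of $\nu$ for pointwise convergence. If a sum of two valuations equals $\nu$ as a functional, then by Lemma 2.2 each summand at infinity is proportional to $\nu$. So Step 1 has the following consequence.

\smallskip
$(*)$ For every neighborhood $U$ of $\nu$ and every $\eta>0$, if $\ell$ is large, then all branches of $\Gamma_\ell$ of weight at least $\eta$ lie in $U$.

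\medskip
{\bf Step 3.} {\it The valuation $\nu$ is divisorial.}

Otherwise, let $p$ be the superattracting point from Theorem 2.2. Being centered at $p$ is an open condition. So by $(*)$ some $\Gamma_\ell$ has a branch $w$ centered at $p$. The maximal ideal of $p$ contains a local equation of $H$, and $f^{2*}$ maps this ideal into its square. So $w(f^{2n*}H)\geq2^n$, and $\Gamma_\ell$ is not slow.

\medskip
{\bf Step 4.} {\it The degrees $d_\ell$ are bounded, and $\delta_\ell=\lambda$ for large $\ell$.}

Let $\nu$ be proportional to $\ord_E$, for a boundary component $E$ of a model $X$ over $\C$. Exchanging the coordinates if necessary, assume that $\nu(x)=-1$. Since $f_*\nu=\lambda\nu$, the number $\lambda$ is an integer, and $f$ induces a nonconstant map $\sigma:E\to E$ with $\lambda\deg\sigma\leq e$. So $\deg\sigma<\lambda$. The function $\psi=(x\circ f)/x^\lambda$ has order zero along $E$.

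Choose a finite set $B\subset E$ such that, at every point of $E\setminus B$, the map $f:X\dashrightarrow X$ is regular and pulls $E$ back to $\lambda E$, the map $\sigma$ is unramified, and $\psi$ is a unit. At such a point $f$ is a finite germ of degree $\lambda$. Enlarge $B$ so that it contains the whole cycle of each of its $\sigma$-periodic points. For $z\in B$ choose local parameters $u_z,\zeta_z$ at $z$, where $u_z$ is an equation of $E$.

A branch $w$ near $\nu$ is centered at a point $z\in E$. If $z\in B$, put
$$\tau(w)=w(\zeta_z)/w(u_z).$$
This number is positive, and it tends to zero as $w$ approaches $\nu$.

Let $\phi$ be a rational function of order zero along $E$, whose restriction to $E$ has order $a$ at $z\in B$. We can write $\phi=\zeta_z^a\phi_1(1+\phi_2)$, where $\phi_1$ is a unit at $z$ and $\ord_E\phi_2>0$. Therefore $w(\phi)=a\,w(\zeta_z)$ for all branches $w$ centered at $z$ and close enough to $\nu$. We apply this to the pullbacks of affine coordinates around $\sigma(z)$, to $\psi$, and, when $\sigma(z)\in B$, to $\zeta_{\sigma(z)}\circ f$ and $(u_{\sigma(z)}\circ f)/u_z^\lambda$. We obtain a neighborhood $U$ of $\nu$ and a constant $\rho<1$ such that every branch $w\in U$, with center $z$, has the following properties.

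1) The center of $f_*w$ is $\sigma(z)$, and $-w(x)\geq|w|/2$.

2) If $z\notin B$, then $(f_*w)(x)=\lambda w(x)$. If $z\in B$, then $(f_*w)(x)=(\lambda+O(\tau(w)))\,w(x)$.

3) If $z$ and $\sigma(z)$ lie in $B$, then $\tau(f_*w)\leq\rho\,\tau(w)$.

\noindent For (3), note that $\tau(f_*w)\leq\tau(w)\deg\sigma/(\lambda+O(\tau(w)))$.

Suppose that $w,f_*w,\dots,f_*^{n-1}w$ all lie in $U$. Their centers visit each non-periodic point of $B$ at most once. Once they reach a periodic point of $B$, they stay in $B$, and $\tau$ decreases geometrically. So the sum of the error terms in (2) is small, independently of $n$, provided that $U$ is small. After shrinking $U$ we get
$$|f_*^nw|\geq\lambda^n|w|/4.$$
On the other hand, $Z_{\Gamma_\ell}(f^{n*}H)\leq d_\ell\deg f^n\leq C\lambda^nd_\ell$, for a constant $C\geq1$. Hence, if $w_\ell,\dots,w_{\ell-n+1}$ lie in $U$, the weight of $w_{\ell-n}$ is at least $1/(4C)$ times the weight of $w_\ell$.

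Put $\eta=1/(8C)$, and let $(*)$ hold for this $U$ and $\eta$ and all $\ell\geq\ell_0$. Choose a sequence $(w_\ell)$ whose weight is at least $1/2$ infinitely often. Descending induction from these indices shows that the weight of $w_\ell$ is at least $\eta$ for every $\ell\geq\ell_0$. By $(*)$, $w_\ell/|w_\ell|\to\nu$.

The centers $z_\ell$ of the $w_\ell$ satisfy $\sigma(z_{\ell+1})=z_\ell$. Suppose $z_\ell\in B$ infinitely often. Then some point of $B$ occurs infinitely often, so it is periodic, and all $z_\ell$ with $\ell\geq\ell_0$ lie in its cycle. Now (3) gives $0<\tau(w_\ell)\leq\rho\,\tau(w_{\ell+1})$, which contradicts $\tau(w_\ell)\to0$.

So $z_\ell\notin B$ for large $\ell$. The germ of $f$ at $z_\ell$ has degree $\lambda$, and it maps the branch $w_\ell$ to $w_{\ell-1}$ with degree $\delta_\ell$. Hence $\delta_\ell\leq\lambda$. By (2), $\lambda w_\ell(x)=\delta_\ell w_{\ell-1}(x)$. Thus the positive integers $-w_\ell(x)$ do not increase, and so are eventually constant. This gives $\delta_\ell=\lambda$ for large $\ell$. Finally, $d_\ell\leq|w_\ell|/\eta\leq-2w_\ell(x)/\eta$.

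\medskip
{\bf Step 5.} {\it We have $e=\lambda$.}

Let $d$ be a bound for the $d_\ell$, and let $g_\ell\in K[x,y]$ be an equation of $\Gamma_\ell$. Let $\Nm:\Qb(x,y)\to\Qb(x,y)$ be the norm of the field extension defined by $f^*$. For $g$ of degree at most $d$, $\Nm(g)$ is a form of degree $e$ in the coefficients of $g$, and it is nonzero if $g\neq0$. After multiplication by a fixed common denominator $q$, it defines a morphism of degree $e$ between projective spaces of polynomials. So, for the projective height of polynomials,
$$h(q\Nm(g))=e\,h(g)+O(1).$$
The map $f$ is finite over the complement of some curve, and there the divisor of $\Nm(g)$ is the push-forward of the divisor of $g$. So, for large $\ell$, $q\Nm(g_{\ell+1})$ is $g_\ell^\lambda$ times a polynomial from a finite list, up to a scalar. By Gelfond's inequality,
$$e\,h(g_{\ell+1})=\lambda\,h(g_\ell)+O(1).$$
We know that $\lambda=\delta_\ell\leq e$. If $\lambda<e$, then the heights $h(g_\ell)$ are bounded. This contradicts Northcott's theorem, since the $\Gamma_\ell$ are distinct curves over $K$ of bounded degree.

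\medskip
{\bf Step 6.} {\it Construction of $t$.}

We work over $\Qb$, with large $\ell$. As $\delta_{\ell+1}=e$, the curve $\Gamma_{\ell+1}$ is the only component of $f^{-1}(\Gamma_\ell)$ that dominates $\Gamma_\ell$, and its multiplicity is one. So $g_\ell\circ f=g_{\ell+1}b_\ell$, where $b_\ell$ is a product of equations of curves contracted by $f$. There are finitely many such curves, so up to scalars there are finitely many $b_\ell$.

Fix $L$ with $e^L>d^2$. Color each $\ell$ by the sequence $(b_\ell,\dots,b_{\ell+L-1})$, taken up to scalars. We may assume that every color occurs infinitely often. If $\ell_1,\ell_2,\ell_3$ have the same color, then
$$[g_{\ell_1}:g_{\ell_2}:g_{\ell_3}]\circ f^L=[c_1g_{\ell_1+L}:c_2g_{\ell_2+L}:c_3g_{\ell_3+L}]$$
for some constants $c_i$. If $[g_{\ell_1}:g_{\ell_2}:g_{\ell_3}]$ were a dominant map to $\PP^2$, the left side would have topological degree at least $e^L$, and the right side at most $d^2$. So it is not dominant. Therefore the ratios $g_\ell/g_{\ell'}$ within one color $c$ generate a field of transcendence degree one. By L\"uroth's theorem, its algebraic closure in $\Qb(x,y)$ has the form $\Qb(t_c)$. The function $t_c$ is constant on every $\Gamma_\ell$ of color $c$, because a nonconstant rational function of $t_c$ vanishes there.

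By the pigeonhole principle, there are a color $c$ and an integer $m\geq1$ such that $\ell$ and $\ell+m$ both have color $c$ for infinitely many $\ell$. Then $t_c$ and $t_c\circ f^m$ are both constant on infinitely many curves $\Gamma_{\ell+m}$. A dominant map of surfaces contracts finitely many curves, so these two functions are algebraically dependent. Hence $t_c\circ f^m=\gamma(t_c)$.

Take $\ell$ of color $c$ and $j\geq0$ with $\ell+j=am$ for an integer $a$. The function $t=t_c\circ f^j$ satisfies $t\circ f^m=\gamma(t)$ and is constant on $\Gamma_{am}$. So $t\circ f^{am}$ is constant on $\Gamma_{am}$, which means that $t$ is constant on $\Gamma_0$. $\square$

\section{Height Inequalities and Certificates}

We denote by $h$ the absolute logarithmic Weil height. We start with dimension one, where the result is folklore.

\begin{Proposition}
1) Given a rational function $\gamma$ over $\Qb$ and points $a,b\in\PP^1(\Qb)$, one can decide whether $a$ is preperiodic, and whether $\gamma^n(a)=b$ for some $n\geq0$.

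2) The Orbit Problem for a polynomial map $f$ of the plane is decidable if one is also given a closed set $Y\neq\A^2$ with $P\in Y$ and $f(Y)\subset Y$.
\end{Proposition}

{\bf Proof.} 1) If $\deg\gamma\geq2$, then $h(\gamma(z))\geq2h(z)-C$ with a computable $C$. The orbit either repeats or reaches a height above $\max(C,h(b))$, after which the heights increase. If $\deg\gamma=1$, then $\gamma$ is conjugate to $z+1$ or to $cz$. In the last case use that $h(c^n)=nh(c)$, and that $h(c)>0$ unless $c$ is a root of unity. Constant maps are trivial.

2) Each component of $Y$ is mapped into a component. After checking finitely many terms and splitting $n$ into residue classes, we may replace $f$ by an iterate and assume that $Y$ is irreducible. We may also assume that $f$ is not constant on $Y$. Then $f$ lifts to the normalization of $Y$. Choose a lift of $P$, and consider the finitely many lifts of $Q$. In genus zero, apply (1). In positive genus, the Riemann--Hurwitz formula shows that the lift is an automorphism of the projective model that permutes the places at infinity. It has finite order, so the orbit is finite. $\square$

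For the rest of this section, $K$ is a number field, $S$ is a finite set of places that contains the archimedean ones, and $f$ is a dominant map with coefficients in the ring $\cO_S$ of $S$-integers. Normalize the absolute values $\|\cdot\|_v$ so that the product formula holds and they compute $h$. For archimedean $v$, let $\Omega_v=\C$. For finite $v$, let $\Omega_v$ be an algebraically closed valued extension of $K_v$ with value group $\R_{>0}$. For $P=(P_v)\in\prod_{v\in S}\Omega_v^2$, put
$$h(P)=\sum_{v\in S}\log\max(1,\|x(P_v)\|_v,\|y(P_v)\|_v).$$
On $\cO_S^2$, embedded diagonally, this is the Weil height.

\begin{Definition} A {\bf certificate} for $f$ consists of an integer $N\geq1$ and a finite set $\cG$ of nonzero polynomials over $\cO_S$ with the following property. If $P\in\prod_{v\in S}\Omega_v^2$ satisfies $h(f^N(P))\geq\log N$ and
$$\prod_{v\in S}\|g(P_v)\|_v\geq1\quad\text{for all } g\in\cG,$$
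then $h(f^j(P))>h(f^N(P))$ for some $j$ with $0\leq j\leq2N$.
\end{Definition}

By the product formula, the displayed condition holds for every $P\in\cO_S^2$ at which no $g\in\cG$ vanishes.

\begin{Theorem} (Maximum Principle for Heights)

If $f$ is not fibered, then it has a certificate. One can decide whether a given pair $(N,\cG)$ is a certificate.
\end{Theorem}

{\bf Proof.} Enumerate the nonzero elements $g_1,g_2,\dots$ of $\cO_S[x,y]$. Put $\cG_n=\{g_i\circ f^j: i\leq n,\ 0\leq j\leq2n\}$. Suppose that no $(n,\cG_n)$ is a certificate, and let $P^{(n)}$ be a point that shows this. Then $h_n=h(f^n(P^{(n)}))$ tends to infinity, and $h(f^{n+j}(P^{(n)}))\leq h_n$ for $|j|\leq n$. Fix a non-principal ultrafilter. For $v\in S$, $j\in\Z$ and $g\in K[x,y]$, put
$$w_{v,j}(g)=-\lim_n\frac{\log\|g(f^{n+j}(P^{(n)}_v))\|_v}{h_n}.$$
Bounded terms disappear in this limit. So $w_{v,j}$ is a valuation, even for archimedean $v$, and $w_{v,j}(g)\geq-\deg g$. Every $g\neq0$ is a scalar multiple of some $g_i$. Hence $w_{v,j}(g)$ is finite and $\sum_vw_{v,j}(g)\leq0$.

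Thus the $Z_j=\sum_vw_{v,j}$ are profiles over $K$. We have $f_*Z_j=Z_{j+1}$, $Z_j\cdot H\leq1$ and $Z_0\cdot H=1$. This contradicts Theorem 3.1.

For the second assertion, let $p_1,\dots,p_r\in K[x,y]$. The set
$$\{(\|p_1(P)\|_v,\dots,\|p_r(P)\|_v):P\in\Omega_v^2\}\subset\R^r$$
is semialgebraic over the real algebraic numbers, and a description of it is computable. For archimedean $v$ this is Tarski's theorem. For finite $v$ it follows from effective quantifier elimination for algebraically closed valued fields \cite{Weispfenning}, which describes the set by inequalities between monomials with coefficients in $\|K^*\|_v$. After exponentiating the heights, the definition of a certificate becomes a first-order sentence about finitely many such sets. By Tarski's theorem it is decidable. $\square$

On curves that are not slow, the usual theory of heights is enough.

\begin{Lemma} Let $\Gamma$ be an irreducible curve over $\Qb$ with $\deg_j\Gamma\geq2\deg_N\Gamma+(\deg\Gamma)^2$. Then $h(f^j(P))\geq2h(f^N(P))-C$ for all $P\in\Gamma(\Qb)$, with a computable $C$.
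\end{Lemma}

{\bf Proof.} On the smooth projective model of $\Gamma$, the degree of $f^{j*}H-2f^{N*}H$ is at least twice the genus. So this divisor has no base points. Apply Weil's height machine, whose constants are effective \cite[Section B.3]{HS}. $\square$

For slow curves we use Runge's theorem in the following form \cite[Theorem 2]{Levin}. If the poles of a rational function $\phi$ on a smooth projective curve over $K$ form more than $|S|$ closed points, then the set of $K$-points at which $\phi$ takes values in $\cO_S$ is finite and computable.

\begin{Proposition} Suppose $f$ is not fibered, and $\Gamma$ is a slow irreducible curve over $\Qb$ that is not periodic. Then one can find data of one of the following two forms.

$\alpha$) An integer $\ell\geq0$ and a finite set $\Sigma_\Gamma$ that contains $f^\ell(\cO_S^2)\cap\Gamma$.

$\beta$) A nonconstant $t\in\Qb(x,y)$, constant on $\Gamma$, and an identity $t\circ f^m=\gamma(t)$ with $m\geq1$.
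\end{Proposition}

{\bf Proof.} Call an irreducible curve over $\Qb$ {\bf sparse} if it is not defined over $K$, or if it is defined over $K$ and has more than $|S|$ places at infinity over $K$. The $S$-integral points of a sparse curve form a finite computable set. In the first case they lie on the intersection with a conjugate curve. In the second case, apply Runge's theorem to a linear form that has a pole at every place at infinity, and add the singular points.

Suppose that, for some $\ell$, all the curves $\Gamma'$ with $f^\ell(\Gamma')=\Gamma$ are sparse. The other components of $f^{-\ell}(\Gamma)$ are contracted by $f^\ell$ to points. This gives ($\alpha$).

Suppose there is no such $\ell$. If a curve is not sparse and its image is a curve, then the image is not sparse. By K\"onig's lemma, there is an infinite chain of non-sparse curves with $\Gamma_0=\Gamma$ and $f(\Gamma_{\ell+1})=\Gamma_\ell$. They are distinct, because $\Gamma$ is not periodic. By Theorem 4.1, data ($\beta$) exist.

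So one tests $\ell=0,1,2,\dots$, and in parallel enumerates the triples $(t,m,\gamma)$. One of the two searches ends. $\square$

\section{The Algorithm}

We now prove Theorem 1.1. Choose $K$ and $S$ so that $f$, $P$ and $Q$ are defined over $\cO_S$. We run three procedures in parallel. A procedure may run forever or give up, but any answer that it returns is correct. We will see that at least one of them returns an answer.

\medskip
{\bf Procedure A.} Enumerate the closed sets $Y\neq\A^2$ over $\Qb$. When one is found with $P\in Y$ and $f(Y)\subset Y$, apply Proposition 5.1. This succeeds whenever the orbit of $P$ is not Zariski dense. In particular, it succeeds if $f$ is not dominant.

\medskip
{\bf Procedure B.} Search for polynomials $t$ and $\gamma$ over $\Qb$, with $t$ nonconstant, such that $t\circ f=\gamma(t)$. If $t(P)$ is preperiodic for $\gamma$, give up; the orbit of $P$ is then not dense. Otherwise there is at most one $n$ with $\gamma^n(t(P))=t(Q)$. Use Proposition 5.1 to find it, if it exists, and test whether $f^n(P)=Q$. This succeeds whenever $f$ is fibered and the orbit is dense.

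\medskip
{\bf Procedure C} is run only for dominant $f$. We will see that it succeeds whenever $f$ is not fibered and the orbit is dense. It begins with three preparatory steps, which end if $f$ is not fibered.

1) Find a certificate $(N,\cG)$, using Theorem 5.1. Let $G$ be the product of the elements of $\cG$.

2) For each irreducible component $\Gamma$ of the curve $G=0$ over $\Qb$, find $j$ such that one of the following holds:

\quad a) $f^j(\Gamma)$ is a point;

\quad b) $f^j(\Gamma)$ is a periodic curve with birational return map;

\quad c) $\deg_j\Gamma\geq2\deg_N\Gamma+(\deg\Gamma)^2$.

\noindent This is possible by Corollary 3.1. Let $M\geq2N$ be a bound for these $j$. Let $Y$ be the union of the cycles of curves found in case (b), so that $f(Y)\subset Y$.

3) Let $\cN$ be the finite set that consists of the curves contracted by $f$ and of the components of $f^{-1}(Y)$ not contained in $Y$. All these curves are slow and not periodic. Apply Proposition 5.2 to each $\Gamma\in\cN$. In case ($\beta$), let $\Sigma_\Gamma$ be the set of points of $\A^2$ at which $t$ is indeterminate. Put
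$$\Sigma=\{Q\}\cup\bigcup_{\Gamma\in\cN}\Sigma_\Gamma.$$

\begin{Proposition} Suppose steps (1)--(3) have been completed. Given $P_0\in\cO_S^2$, one can either establish that its orbit is not Zariski dense, or decide whether $f^n(P_0)\in\Sigma$ for some $n\geq1$.
\end{Proposition}

{\bf Proof.} Put $P_i=f^i(P_0)$. Suppose that $n\geq1$ is the least index with $P_n\in\Sigma$. It is enough to compute an upper bound for $n$ without knowing $n$.

First we compute $L\geq1$ such that
$$P_i\ \text{lies on no curve of}\ \cN\ \text{for}\ L\leq i<n.\eqno{(6.1)}$$
Let $\Gamma\in\cN$. In case ($\alpha$), if $i\geq\ell$ and $P_i\in\Gamma$, then $P_i\in\Sigma$. So it suffices to take $L\geq\ell$.

In case ($\beta$), compute $P_1,\dots,P_m$. If one of them lies in $\Sigma$, we are done. Otherwise $t$ is defined at these points. Suppose that $t(P_a)$ is preperiodic for $\gamma$, for some $a$ with $1\leq a\leq m$. Consider the union of the members of the pencil defined by $t$ over the finite orbit of $t(P_a)$. It contains $P_a$ and all the indeterminacy points of $t$, and it is mapped into itself by $f^m$. So the orbit of $P_0$ is not dense, and we stop.

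Suppose that no $t(P_a)$ is preperiodic. As $t$ is defined at $P_1,\dots,P_{n-1}$, we have $t(P_{a+mb})=\gamma^b(t(P_a))$ whenever $a+mb<n$. For each $a$ there is at most one $b$ for which the right side equals the value of $t$ on $\Gamma$, and Proposition 5.1 finds it. Take $L$ larger than all the resulting numbers $a+mb$. This gives (6.1).

If $P_L\in Y$, the orbit is not dense, and we stop. Otherwise
$$P_i\notin Y\quad\text{for}\ L\leq i\leq n.\eqno{(6.2)}$$
Indeed, the point preceding the first entry into $Y$ lies on a curve of $\cN$.

Let $\Sigma^{(0)}=\Sigma$. Let $\Sigma^{(a+1)}$ be the set of points of $f^{-1}(\Sigma^{(a)})$ that lie on no curve contracted by $f$. These sets are finite and computable. By (6.1), $P_i\in\Sigma^{(n-i)}$ for $L\leq i\leq n$.

Now choose $i$ with $0\leq i\leq n$ for which $h(P_i)$ is largest. If $i<L+N$, then $P_i$ is one of finitely many known points. If $i\geq L+N$ and $i>n-M$, then $P_i$ lies in $\Sigma^{(0)}\cup\dots\cup\Sigma^{(M)}$. In the remaining case, put $r=i-N$. Then $L\leq r\leq n-M$, and
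$$h(P_{r+j})\leq h(P_{r+N})\quad\text{for}\ 0\leq j\leq M.$$
If $G(P_r)\neq0$, the certificate gives $h(P_i)<\log N$. Suppose $P_r$ lies on a component $\Gamma$ of $G=0$. In case (a), one of $P_r,\dots,P_{r+M-1}$ lies on a curve contracted by $f$, contrary to (6.1). In case (b), $P_{r+M}\in Y$, contrary to (6.2). In case (c), Lemma 5.1 gives
$$h(P_i)\geq h(P_{r+j})\geq2h(P_i)-C,$$
so $h(P_i)\leq C$.

In all cases we have a computable bound, independent of $n$, for the heights of $P_0,\dots,P_n$. The points $P_1,\dots,P_n$ are distinct, since a repetition would give an earlier visit to $\Sigma$. So $n$ is at most the number of points of $K^2$ of height at most this bound. That number is finite and computable, by Northcott's theorem. $\square$

Procedure C ends as follows. If $P=Q$, answer yes. Otherwise apply Proposition 6.1 to $P$. If the orbit is found not to be dense, give up. If it never visits $\Sigma$ at a positive time, answer no. Otherwise compute the first such visit. If it is at $Q$, answer yes. If it is at another point of $\Sigma$, start again from that point. Should some point of $\Sigma$ be met twice before $Q$ is met, the orbit is finite and misses $Q$, so answer no. This takes at most $|\Sigma|+1$ rounds.

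The correctness of these answers depends only on the data verified in steps (1)--(3). If $f$ is not fibered and the orbit of $P$ is dense, then these steps end and the procedure does not give up. So Procedures A, B and C together cover all cases, and Theorem 1.1 is proved. $\square$

\section{Informal Remarks and Open Questions}

We have no bound for the running time. The certificate of Theorem 5.1 and the data of Proposition 5.2 are found by searches that are known to end only through compactness arguments. It would be good to bound them in terms of the degree and the height of $f$, and of $K$ and $S$.

We also do not decide whether an orbit meets an arbitrary curve, which would be an effective form of Xie's theorem. The Orbit Problem needs this only for slow curves. For other curves, the iterated preimages may have few places at infinity over $K$, even when they have very many over $\C$. Runge's method then gives nothing.

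Finally, the proof is two-dimensional in an essential way. It relies on the Lorentzian intersection form on $\cH$, and on the fact that every exceptional locus consists of finitely many curves and points. The Orbit Problem for polynomial maps in three or more variables remains open.

\begin{thebibliography}{99}

\bibitem{AP} I. V. Arzhantsev, A. P. Petravchuk, Closed polynomials and saturated subalgebras of polynomial algebras, Ukrainian Math. J. 59 (2007).

\bibitem{GVF} I. Ben Yaacov, P. Destic, E. Hrushovski, M. Szachniewicz, Globally valued fields: foundations, preprint, 2024.

\bibitem{Borisov} A. Borisov, On resolution of compactifications of unramified planar self-maps, arXiv preprint, 2011.

\bibitem{BFJ} S. Boucksom, C. Favre, M. Jonsson, Degree growth of meromorphic surface maps, Duke Math. J. 141 (2008), 519--538.

\bibitem{CS} G. S. Call, J. H. Silverman, Canonical heights on varieties with morphisms, Compositio Math. 89 (1993), 163--205.

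\bibitem{Skolem} Decidability of the Skolem Problem for integer linear recurrence sequences, arXiv:2612.20482.

\bibitem{FJ} C. Favre, M. Jonsson, Dynamical compactifications of $\C^2$, Ann. of Math. 173 (2011), 211--248.

\bibitem{HS} M. Hindry, J. H. Silverman, Diophantine Geometry: An Introduction, Graduate Texts in Math. 201, Springer, 2000.

\bibitem{JW} M. Jonsson, E. Wulcan, Canonical heights for plane polynomial maps of small topological degree, Math. Res. Lett. 19 (2012).

\bibitem{KL} R. Kannan, R. J. Lipton, Polynomial-time algorithm for the orbit problem, J. ACM 33 (1986), 808--821.

\bibitem{Levin} A. Levin, Variations on a theme of Runge: effective determination of integral points on certain varieties, J. Th\'eor. Nombres Bordeaux 20 (2008); arXiv:0805.1345.

\bibitem{MW} Y. Matsuzawa, L. Wang, Arithmetic degrees and Zariski dense orbits of cohomologically hyperbolic maps, Trans. Amer. Math. Soc. 377 (2024).

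\bibitem{Moosbrugger} M. Moosbrugger, Positivity is undecidable for polynomial maps, arXiv:2612.22225.

\bibitem{MMK} J. M\"ullner, M. Moosbrugger, L. Kov\'acs, Strong invariants are hard, Proc. ACM Program. Lang. 8 (POPL 2024); arXiv:2307.10902.

\bibitem{Silverman} J. H. Silverman, Geometric and arithmetic properties of the H\'enon map, Math. Z. 215 (1994), 237--250.

\bibitem{Terskii} K. Terskii, Certified $p$-adic normal forms: an Eliasson--Vey theorem and zero sets of orbits, arXiv:2611.29586.

\bibitem{Weispfenning} V. Weispfenning, Quantifier elimination and decision procedures for valued fields, in: Models and Sets, Lecture Notes in Math. 1103, Springer, 1984, 419--472.

\bibitem{Whang} J. P. Whang, On periodic orbits of polynomial maps, arXiv:2305.13529.

\bibitem{XieVal} J. Xie, Intersections of valuation rings in $k[x,y]$, Proc. London Math. Soc. 111 (2015).

\bibitem{Xie} J. Xie, The dynamical Mordell--Lang conjecture for polynomial endomorphisms of the affine plane, Ast\'erisque 394 (2017).

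\end{thebibliography}

\end{document}
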